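\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ques}[prop]{Question}
\newtheorem{quess}[prop]{Questions}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\inter{\mathop{\rm int}\nolimits}
\def\co{\colon\thinspace}

\begin{document}
\title{Holomorphic exotic planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which proper embeddings of surfaces in $\R^4$ are realized by complex curves in $\C^2$. We construct a continuum of smoothly distinct complex curves that are all topologically isotopic to a line, answering a question of Gompf. We show that up to topological isotopy, the complex curves in $\C^2$ are exactly the oriented surfaces without local maxima. We also see that the interior of every compact surface in the 4-ball with nonempty boundary has a continuum of exotic copies, and that every finite kinkiness at infinity is realized by uncountably many exotic planes.
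\end{abstract}
\maketitle

\section{Introduction}\label{Intro}

Complex analysis places strong restrictions on how a surface can be knotted. A polynomial embedding $\C\to\C^2$ is always standard (Abhyankar--Moh \cite{AM}), and the links cut out of round spheres by complex curves are precisely the quasipositive ones (Rudolph \cite{R1}, Boileau--Orevkov \cite{BO}). Much less is known about a transcendental curve as a whole, since its distance function may have infinitely many critical points. Such infinite behavior is also the source of Gompf's {\em exotic planes} \cite{G}, which are smooth, proper embeddings of $\R^2$ in $\R^4$ that are topologically but not smoothly isotopic to the standard plane. Gompf constructed uncountably many of these, with pairwise distinct ends, that are {\em generated by unknots} \cite[Theorem~1.5(a)]{G}. This means that for each compact $A\subset\R^4$, some disk in the plane containing its intersection with $A$ can be capped off outside $A$ to form an unknotted sphere. He asked whether an exotic plane can be holomorphic, symplectic or Lagrangian \cite[Questions~6.14]{G}. Teng \cite{T} constructed an exotic plane that can be made Lagrangian or symplectic, and Eli \cite{E} showed that its double branched cover is a Stein exotic $\R^4$. The holomorphic case was left open in \cite{T}. We show that the whole of Gompf's statement holds for complex curves. (A {\em complex curve in $\C^2$} will always be nonsingular and closed as a subset.)

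\begin{thm}\label{planes}
There is a family of complex curves in $\C^2$, with the cardinality of the continuum, each of which is an exotic plane generated by unknots. No two of the resulting pairs have diffeomorphic ends. In particular, no two of the curves are smoothly isotopic.
\end{thm}

\noindent Earlier transcendental examples were made by placing compact curves with knotted boundary in Fatou--Bieberbach domains. This gave the topologically knotted disks of Baader, Kutzschebauch and Wold \cite{BKW} and the exotic pairs of Hayden \cite{H}. To obtain a topologically standard end, we instead add infinitely many handles to the curve while controlling the smooth type at every stage.

The same construction determines all topological types of complex curves in $\C^2$. Call a smooth, proper surface in $\R^4$ {\em ribbon} if the distance from some point restricts to a Morse function without local maxima. Complex curves are ribbon by the maximum principle. In the topological category, there is no other constraint.

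\begin{thm}\label{class}
A proper, oriented, locally flat surface in $\R^4=\C^2$ is topologically isotopic to a complex curve if and only if it is topologically isotopic to a ribbon surface.
\end{thm}

\noindent The surface may have infinite genus, infinitely many components, or wild ends. Pushing in a Seifert surface shows, for example, that every oriented link is the topological link at infinity of a complex curve. Theorem~\ref{class} is an analogue for curves of Gompf's theorem that the interior of every oriented 2-handlebody is homeomorphic to a Stein surface \cite{Ann}, and we borrow his idea of correcting framings with Casson handles. A related statement in the compact setting is that every link is topologically concordant to a strongly quasipositive one (Borodzik--Feller \cite{BF}).

We also sharpen two other results of \cite{G}. By \cite[Corollary~4.4]{G}, the interior of a compact, orientable surface in $B^4$ with nonempty boundary has infinitely many exotic copies, and \cite[Question~6.6]{G} asks for uncountably many.

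\begin{thm}\label{compact}
Let $F$ be a compact surface, not necessarily orientable, embedded rel boundary in a compact, oriented 4-manifold $W$. Suppose that some component of $\partial F$ meets no embedded sphere in $\partial W$ transversely in exactly one point. Then $\inter F$ is topologically isotopic to a continuum of smooth surfaces in $\inter W$ that determine pairwise nondiffeomorphic pairs. In particular, this holds whenever $W=B^4$ and $\partial F\ne\emptyset$.
\end{thm}

By \cite[Theorem~1.3]{G}, each value of the kinkiness at infinity $\kappa^\infty$ is realized by some exotic plane. (We recall this invariant and the genus $g^\infty$ in Section~\ref{Genus}.) A short counting argument applied to Gompf's examples settles the finite cases of \cite[Problems~6.8(a)]{G}:

\begin{thm}\label{kink}
For all integers $m,n\ge0$, there are uncountably many pairwise nonisotopic exotic planes with $\kappa^\infty=(m,n)$ and $g^\infty=\max\{m,n\}$.
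\end{thm}

Section~\ref{Tools} collects what we need about ribbon surfaces, Casson handles and braids. In Section~\ref{Curves} we construct complex curves and prove Theorem~\ref{class}. Section~\ref{Branch} distinguishes surfaces by their branched covers and proves the remaining theorems, and Section~\ref{Questions} lists some problems that we leave open. Manifolds and maps are smooth unless stated otherwise, surfaces are properly embedded, and isotopies are ambient. Surfaces are oriented except in Theorem~\ref{compact}, and need not be connected. We use without comment that two surfaces in $\R^4$ related by an orientation-preserving homeomorphism or diffeomorphism of $\R^4$ are isotopic in that category \cite[Section~1]{G}.

\section{Basic tools}\label{Tools}

We will build surfaces as increasing unions of pieces lying in 4-balls. We first describe how such pieces are enlarged, then review Casson handles, and finally give a criterion for an enlargement to be positively braided.

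\subsection{Ribbon extensions}\label{Ribbon}
A {\em ball pair} is a 4-ball $K$ together with a compact surface $F\subset K$. We usually denote it by $K$, and write $L=\partial F$. A {\em diagram} on $L$ consists of finitely many disjoint oriented disks in $S^3-L$, called {\em births}, and finitely many disjoint bands. The bands are attached, respecting orientations, to $L$ and the boundaries of the births, and may pass through the births. Inserting the births at one level of a collar $S^3\times[0,1]$ and the bands at a higher level produces a larger ball pair. We call this, or any pair diffeomorphic to it rel $K$, a {\em ribbon extension} of $K$. Handles can be reordered, so a ribbon extension of a ribbon extension is again one. A ribbon surface in $\R^4$ is exhausted by round balls, each a ribbon extension of the previous one.

We will also use {\em dotted disks} $D_i$. These are disjoint disks in $S^3$ that avoid $L$ and the births, and cut transversely across the bands. Push their interiors into the collar below the level of the bands, and delete tubular neighborhoods. We call the resulting pair $T$ a {\em dotted extension} of $K$. Cutting the bands along the disks $D_i$ exhibits $T$ as a ball pair $B$ together with {\em cabled 1-handles}
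$$H_i=I\times(B^3,\ m_i\text{ trivial arcs}),$$
where $m_i$ counts the passages of bands through $D_i$. Framed curves $c_i$ in $\partial T$, disjoint from the surface, are {\em dual} to the dotted disks if $c_i$ meets $D_j$ in $\delta_{ij}$ points. Attaching 2-handles along them cancels the handles $H_i$. The result is the ribbon extension of $B$ that has, for each $i$, a {\em cable} of $m_i$ parallel bands following $c_i$ and twisted according to its framing. In the original diagram, we erase $D_i$ and {\em reroute} the bands that passed through it along $c_i$.

\subsection{Casson handles}\label{Casson}
We refer to \cite[Chapter~6]{GS} and \cite[Section~2.4]{G} for the following descriptions. A kinky handle with $k_\pm$ double points of each sign, attached along a framed curve $c$, is obtained as follows. Attach a 2-handle along $c$ with the framing lowered by $2(k_+-k_-)$, then self-plumb it. Each self-plumbing takes place in a small ball meeting $c$ in an arc. It pushes a finger of $c$ through another strand to form a clasp of the given sign, carrying the framing along, and adds a dotted disk across the two legs of the finger. There are standard framed curves dual to the new dotted disks, one in each ball, and 2-handles attached along them convert the kinky handle back into a 2-handle on $c$.

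Attaching kinky handles to these curves instead, and repeating indefinitely, gives nested towers. Their union, with all boundary removed except for the open attaching region, is a Casson handle. It is specified by a signed tree and embeds in the original 2-handle. A {\em refinement} is a Casson handle with a larger tree. It embeds in the original Casson handle rel the attaching region, and any two Casson handles have a common refinement.

\begin{thm}\label{FQ}
{\rm (a) (Freedman \cite{F}.)} Every Casson handle is homeomorphic to $D^2\times\R^2$ rel its attaching region.

{\rm (b) (Quinn \cite[2.2.2 and 2.2.4]{Q}; see \cite[Theorem~5.2]{JSG}.)} Let $Z_0\subset Z_1\subset Z_2$ be compact 4-manifolds, with $Z_k$ obtained from $Z_{k-1}$ by adding $k$-handles. Let $e$ be a topological embedding of a collared neighborhood of $Z_2$ into a smooth 4-manifold $M$, smooth near $Z_0$. Then the 2-handles can be replaced by Casson handles so that the interior of the resulting manifold embeds smoothly in $M$, agreeing with $e$ on $\inter Z_0$.
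\end{thm}

\subsection{Positive extensions}\label{Positive}
Suppose that $L$ is given as a closed braid.

\begin{de}
A ribbon extension is {\em positive} if it has a diagram whose births are small meridian disks of the braid axis, bounding new strands of the braid, and whose bands are positively half-twisted bands along arcs in distinct pages.
\end{de}

We recognize positive extensions using contact topology, for which our reference is \cite{Ge}. Remove a point of the axis, and take cylindrical coordinates $(\rho,\theta,u)$ on the remaining $\R^3$ so that $\theta$ is constant on each page. Let $\xi=\ker(du+\rho^2d\theta)$. Pushing $L$ away from the axis makes it positively transverse to $\xi$. Contact maps will preserve coorientations, and Darboux charts will have the form $\ker(du-y\,dx)$.

Call a birth {\em standard} if it is the image of a disk $\{u=0,\ \rho\le a\}$, with its usual orientation, under a contact embedding of a neighborhood. Call a band {\em Legendrian} if its core is a Legendrian arc along which the band is nowhere negatively tangent to $\xi$. When the band is attached to a positively transverse link, this condition determines its twisting: It has one left half twist relative to a vector field transverse to $\xi$. It can be made positively tangent to $\xi$ along any interior segment of the core. We need three elementary facts.

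\begin{itemize}
\item[(L1)] After isotopy, any band has a Legendrian core, so it differs from a Legendrian band by full twists. Stabilizing a Legendrian arc lowers its contact framing by one.

\item[(L2)] Near any point of a Legendrian arc there are small standard disks that meet the arc once, with either sign. To see this, write $\xi=\ker(du+x\,dy-y\,dx)$. The Legendrian line $\{x=\frac12,\ u=-\frac y2\}$ pierces the unit disk once, and can be given either orientation. A contactomorphism takes it to the $y$-axis, after which contact dilations shrink the disk.

\item[(L3)] The core of a Legendrian band can be pushed off the band through Legendrian arcs. Indeed, the hypothesis gives a vector field along the core that is positively transverse to both the band and $\xi$. If the core is the $x$-axis of a Darboux chart, the $(y,u)$-component of this field is a positive multiple of $(f'(x),1)$ for some $f$. Use the arcs with fronts $u=\varepsilon e^{f(x)}$.
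\end{itemize}

The next lemma is a relative form of Rudolph's correspondence between fronts and fence diagrams \cite{R2}.

\begin{lem}\label{braid}
A diagram with standard births and Legendrian bands determines a positive extension.
\end{lem}

\begin{proof}
The dilations $(\rho,u)\mapsto(a\rho,a^2u)$ shrink a standard disk within itself. Once the births lie in small Darboux balls, a further contact isotopy fixing $L$ moves them to horizontal disks centered on the axis. We regard their boundaries as strands of the braid.

Perturb the cores off the axis, and project them and the braid generically to the $(\theta,u)$-cylinder. A core has slope $-\rho^2$, while a strand of the braid has slope greater than $-\rho^2$. Deform the projection of each core to a fine staircase with slightly rounded corners, keeping its slopes in $[-\infty,0]$. At each crossing, let a core pass vertically if it had the smaller of the two slopes, and horizontally otherwise. In the latter case, the slope conditions show that it is the strand nearer to the axis. Let each core begin and end vertically, which is possible since its slope at an endpoint is smaller than that of the braid. We may assume that the vertical steps lie in distinct pages, and that the horizontal steps and births lie at distinct heights. Nothing separates a horizontal step from the axis, so we can push it radially inward. There we subdivide the band by inserting a small horizontal disk centered on the axis. This adds a canceling birth and band. Every band now has its core in a page.

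It remains to check the twisting. Along a core, $\xi$ is the plane spanned by $\partial_\rho$ and the direction of the projection, cooriented by $\partial_\theta+\partial_u$. This description defines a cooriented plane field along the core throughout the deformation, and the braid stays positively transverse to it at the endpoints. Thus, we can keep each band nowhere negatively tangent to this field. At the end, the plane is horizontal along each horizontal step. We can take the band to be positively tangent to it there, which matches the inserted disk. Along a vertical step the plane is tangent to the page. Hence, each band of the final diagram is nowhere negatively tangent to its page, so it has one left half twist relative to $\partial_\theta$. Since the edges of a band are oppositely oriented, this is a positive crossing.
\end{proof}

\section{Constructing complex curves}\label{Curves}

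We first show that any infinite sequence of positive extensions is realized by a complex curve. We then use Casson handles to find such a sequence inside an arbitrary ribbon surface.

\subsection{Curves in bidisks}\label{Bidisks}
Let $\Pi=\{|z|\le1,\ |w|\le1\}\subset\C^2$.

\begin{de}
A nonsingular complex curve $C$, closed in a neighborhood of $\Pi$, is {\em braided} if $C\cap\Pi$ avoids the face $|w|=1$ and $z|C$ has no critical points on the face $|z|=1$. A {\em model} is the image of such a pair $(\Pi,C)$ under a holomorphic automorphism of $\C^2$.
\end{de}

\noindent After rounding corners, a model is a ball pair whose link is a closed braid. The first half of the next proof is Rudolph's construction \cite{R1}. The shear in the second half comes from constructions of Fatou--Bieberbach domains \cite{St}, \cite{Gl}. What we need from it is that it does not change the smooth pair.

\begin{prop}\label{model}
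Let $K'$ be a positive extension of a model $(\Pi_0,C_0)$, and let $A\subset\C^2$ be compact. Then there is a model $(\Pi_1,C_1)$ with $A\cup\Pi_0\subset\inter\Pi_1$, such that $C_1$ approximates $C_0$ arbitrarily closely on a fixed neighborhood of $\Pi_0$, and $(\Pi_1,C_1)$ is diffeomorphic to $K'$ by a map close to the identity on $\Pi_0$.
\end{prop}

\begin{proof}
Assume $\Pi_0=\Pi$. Over a closed $z$-disk $Y_0$ of radius slightly larger than 1, the curve $C_0$ is the zero set of a monic polynomial in $w$ with holomorphic coefficients. Multiply this by factors $w-2,w-3,\dots$, one for each birth. The $j^{th}$ band lies along an arc $a_j$ in the fiber over a point of $\partial Y_0$. At that point, attach to $Y_0$ a radial segment ending in a small closed disk. Extend the polynomial continuously over the segment by moving the two roots $\partial a_j$ along $a_j$ until they are close together. Over the small disk, let these roots be $c\pm\sqrt{c'(z-z_j)}$, where $z_j$ is its center and $c,c'$ are suitable constants, and keep the other roots constant.

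The union $Y$ of the disks and segments has connected complement. By Mergelyan's Theorem, we can approximate the coefficients uniformly on $Y$ by polynomials in $z$. The new discriminant has one simple zero in each small disk, and none on the segments or near $\partial Y_0$. Choose a closed disk $Q$ with real analytic boundary, containing $Y$ in its interior and containing no further zeros. The approximating curve $C'$ is nonsingular over $Q$, and each small disk contributes a positively half-twisted band along its arc $a_j$. For large $M$, the pair $(Q\times\{|w|\le M\},C')$ is therefore $K'$, and $|w|<M/3$ on its curve.

A Riemann map $\varphi$ from the unit disk to $Q$ extends univalently to a larger disk. Then $(z,w)\mapsto(\varphi(z),Mw)$ maps an open bidisk containing $\Pi$ biholomorphically onto a Runge domain. By Anders\'en--Lempert \cite[Theorem~2.1]{AL}, a biholomorphism from a starshaped domain onto a Runge domain is a locally uniform limit of automorphisms of $\C^2$. Use a close approximation as a new coordinate system. In these coordinates, $C'$ is braided in $\Pi$, the pair $(\Pi,C')$ is $K'$, and $\Pi_0\subset\inter\Pi$. We retain only the part of $C'$ with $|z|\le1+2\varepsilon$ and $|w|\le1$, where $\varepsilon$ is small enough that $|w|<\frac12$ there and $z$ has no critical points with $|z|\ge1$.

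Choose $r>2$ with $A\subset\inter(r\Pi)$. Let $C_1$ be the image of $C'$ under the shear
$$(z,w)\longmapsto\Bigl(z,\ w+\bigl(\tfrac z{1+\varepsilon}\bigr)^N\Bigr).$$
For large $N$, this is close to the identity near $\Pi$ and moves the boundary of $C'$ out of $r\Pi$. The part of $C_1$ in the shell $r\Pi-\inter\Pi$ lies over $1\le|z|\le1+2\varepsilon$. There it is locally a graph $w=g(z)+(z/(1+\varepsilon))^N$, with $|g|<\frac12$ and $|zg'|$ bounded independently of $N$. Lift the radial vector field of the $z$-plane to $C_1$. Along the lift we have $\dot w=zg'+N(w-g)$, so for large $N$,
$$\mathrm{Re}(\overline w\dot w)\ge|w|\bigl(\tfrac N2-|zg'|\bigr)>0\qquad\text{wherever }|w|\ge1.$$
Patching this lift with the radial field of $\C^2$ gives a vector field on the shell, tangent to $C_1$, that increases $|z|$ where $|z|\ge1$ and increases $|w|$ where $|w|\ge1$. Its flow exhibits the shell as a collar of pairs. Thus, $(r\Pi,C_1)$ is still $K'$. The curve avoids the face $|z|=r$, and the inequality shows that $w$ has no critical points on the face $|w|=r$. Rescaling and interchanging the coordinates exhibits the pair as a model.
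\end{proof}

\begin{cor}\label{limit}
Start with a model $K_0$. Inductively choose a positive extension $K_{n+1}$ of $K_n$, relative to the closed braid given by the model for $K_n$, and apply Proposition~\ref{model} to obtain the next model. If the sets $A$ exhaust $\C^2$ and the approximations are successively close enough, then the pair $\bigcup K_n$ is diffeomorphic to $(\C^2,C)$ for a complex curve $C$.
\end{cor}

\begin{proof}
Denote the models by $(\Pi_n,C_n)$. Any curve sufficiently close to $C_n$ near $\Pi_n$ is nonsingular there, and is carried to $C_n$ by a small isotopy preserving $\Pi_0,\dots,\Pi_n$. Choose the later errors to have sum below this tolerance for each $n$. The curves then converge on each $\Pi_n$, hence on $\C^2$, to a complex curve $C$. The pairs $(\Pi_n,C)$ are diffeomorphic to the pairs $K_n$, compatibly with inclusion up to isotopy. By isotopy extension, we can make the diffeomorphisms agree and take their union.
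\end{proof}

\subsection{Positive extensions from Casson handles}\label{Towers}
We need to locate a ball between two consecutive stages of a Casson handle, and to see how it meets the surface. The next lemma adapts the level diagrams of \cite[Section~5.1]{G} to this purpose.

\begin{lem}\label{between}
Let $T$ be a dotted extension of $K$ with dual framed curves $c_i$. Let $T'$ be obtained by attaching a kinky handle to each $c_i$, with $k^i_\pm$ double points of each sign. Then every compact subset of $\inter T$ lies in the interior of a ball $K'\subset\inter T'$ such that
\begin{itemize}
\item[a)] $K'$ is the ribbon extension of $K$ obtained by rerouting along the curves $c_i$, with framings lowered by $2(k^i_+-k^i_-)$, and adding births that are meridian disks of the rerouted cables, and
\item[b)] attaching 2-handles to the standard curves of the kinky handles converts $T'$ into a ribbon extension of $K'$.
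\end{itemize}
\end{lem}

\begin{proof}
Write $T=B\cup\bigcup H_i$ as in Section~\ref{Ribbon}, and cancel each $H_i$ against the 2-handle underlying its kinky handle. This exhibits $T'$ as a dotted extension of $B$, whose cables follow the clasped curves of Section~\ref{Casson}. Put the cables at level $\frac12$ of the collar and push the new dotted disks down to level $\frac14$. After removing a boundary collar from $T$, we see each $H_i$ as a thin neighborhood of its cable, descending to $B$ at both ends.

Consider one clasp, on a cable of $m$ bands. It consists of two hooks. Let $\alpha$ be the hook whose legs pass through the dotted disk $D$, and let $\beta$ be the other. Lower $\alpha$ to level $\frac13$. Since $\beta$ is absent at that level, we can retract $\alpha$ across the position of $\beta$ and out through $D$. Extend this to a level-preserving isotopy, supported between levels $\frac14$ and $\frac12$ and away from $\partial D$. Now the cable is attached without the clasp. Between levels $\frac13$ and $\frac12$, the $2m$ edges of the bands of $\alpha$ return to their old positions by finger moves. We can take these to sweep out $2m$ disjoint parallel half-disks, each crossing $D$ in one arc and pierced once by the position of $\beta$.

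Replace each finger move by a canceling birth and band. The birth is a small disk around the piercing, so it is a meridian disk of the cable $\beta$. The band $\delta$ is the rest of the finger, joining that birth to an edge of $\alpha$. The bands $\delta$ are disjoint from $\beta$, so they can be raised above level $\frac34$. Then lower the births below level $\frac13$ and restore the retracted $\alpha$ to level $\frac12$. Below the bands $\delta$, the surface no longer passes through $D$, so we can also raise the pushed-in copy of $D$ to just above level $\frac34$. None of these moves affects level 1.

Do this at every clasp, and let $K'$ be the union of $B$ with the levels up to $\frac34$. This has the description in (a). The isotopies have carried each $H_i$ to a thin neighborhood of the unclasped cable, so $K'$ contains a copy of $T$ with a boundary collar removed. By uniqueness of collars, we can assume that it contains the given compact set. Each band $\delta$ crosses a single dotted disk once. Thus, $T'$ is obtained from $K'$ by adding a collar and cabled 1-handles, to which the standard curves are dual. Now (b) follows from Section~\ref{Ribbon}.
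\end{proof}

Suppose $K^+$ is a ribbon extension of $K$. Place a small dotted disk across each band, and call the resulting dotted extension $T_0$. Then $T_0$ contains the entire surface, and $K^+$ is recovered from it by attaching 2-handles $h_i$ along meridians of the dotted circles.

\begin{prop}\label{key}
In this setting, suppose that the link of $K$ is a closed braid and that a Casson handle is assigned to each $h_i$. Then there are refinements $CH_i\subset h_i$ such that every compact subset of $X=\inter(T_0\cup\bigcup CH_i)$ lies in the interior of a ball $K'\subset X$ for which
\begin{itemize}
\item[a)] $K'$ is a positive extension of $K$,
\item[b)] $K^+$ is a ribbon extension of $K'$, and
\item[c)] some homeomorphism $X\to\inter K^+$ is the identity on $X\cap T_0$ and near $K'$.
\end{itemize}
\end{prop}

\begin{proof}
Let $T_n$ denote the union of $T_0$ with the first $n$ stages of the Casson handles. We choose the stages inductively so that $T_n$ is a dotted extension of $K$ of the following form. The births are standard and the bands are Legendrian. Each dotted disk is the slice $x=0$ of its own Darboux cube $[-1,1]^3$. In the cube, the bands are positively tangent to $\xi$, with cores of the form $\{y=0,\ u=u_j\}$, $|u_j|<\frac14$. Finally, the attaching curves of the next stage are dual to the dotted disks.

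For $n=0$, isotope the births to be standard and the cores to be Legendrian. A full twist along a dotted disk does not change the pair $T_0$ rel $K$. It twists the corresponding band and changes the framing of the dual curve. By (L1), we can therefore make each band Legendrian, and we choose a small cube around a point of its core.

For the induction, consider one cube and its framed dual curve $c$. Multiply the fronts $u=u_j$ by a positive function of $x$ that equals 1 near $x=\pm1$ and is a small constant for $|x|\le\frac12$. This squeezes the cable as close to the $x$-axis as we wish, and the bound on $|u_j|$ lets it stay in the cube. Choose a Legendrian arc $\gamma$ that leaves the $x$-axis at $x=-\frac12$, follows $c$ in the direction avoiding the dotted disk, and rejoins the axis at $x=\frac12$. Choose $k_\pm$ at least as large as the numbers required by the assigned Casson handle, with $k_+>0$. Take $k_+-k_-$ so large that the framing of $c$, lowered by $2(k_+-k_-)$, is at most the framing induced by the contact framing of $\gamma$. Stabilize $\gamma$ until these agree. Rerouting with the lowered framing now replaces the cores by parallel Legendrian copies of $\gamma$ in its standard neighborhood, and keeps the bands positively tangent to $\xi$. In particular, the rerouted bands are Legendrian.

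It remains to make the self-plumbings, which we do as in \cite{Ann}. For each one, choose a small ball meeting $\gamma$ in an arc, and add two Legendrian Reidemeister I loops to its front. Both types of loop are available, so after further Reidemeister moves we have a right cusp facing a left cusp, with either relative orientation. Stretch the right cusp into a thin finger with two horizontal legs, and push it through the left cusp to form a clasp of the required sign. This is a homotopy through Legendrian immersions, so it carries the contact framing along. Place a new cube and dotted disk around the two legs. If the finger and cable are thin enough, rerouting along the clasped arc gives a diagram of $T_{n+1}$ of the required form. This completes the construction of the Casson handles.

A compact subset of $X$ lies in some $\inter T_n$. Apply Lemma~\ref{between} to $T_n\subset T_{n+1}$. The bands of the resulting ball $K'$ are those rerouted along the unclasped arcs $\gamma$, so they are Legendrian. Its new births are meridian disks of these cables, and can be taken to be standard by (L2). Lemma~\ref{braid} gives (a). Attaching 2-handles to the top stage of $T_{n+1}$ recovers $K^+$, which gives (b). We obtain $X$ by using Casson handles in place of these 2-handles, so (c) follows from Theorem~\ref{FQ}(a).
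\end{proof}

\subsection{Topological types}\label{Types}

\begin{proof}[Proof of Theorem~\ref{class}]
We have already seen that complex curves are ribbon. Conversely, let $F\subset\R^4$ be a ribbon surface, with distance measured from the origin. We construct nested balls $K_n\subset\R^4$ and self-homeomorphisms $\Phi_n$ of $(\R^4,F)$, preserving orientations, such that
\begin{itemize}
\item[(i)] $K_{n+1}$ is a positive extension of $K_n$, with models chosen as in Corollary~\ref{limit},
\item[(ii)] all sufficiently large round balls transverse to $F$ are ribbon extensions of $K_n$, and
\item[(iii)] $\Phi_{n+1}=\Phi_n$ on $K_n$, and $\Phi_{n+1}(K_{n+1})$ contains the ball of radius $n$.
\end{itemize}
Then the maps $\Phi_n$ converge to a homeomorphism from the pair $\bigcup K_n$ onto $(\R^4,F)$, and Corollary~\ref{limit} completes the proof.

Begin with a small ball disjoint from $F$, modeled by the empty curve, and the identity map. Given $K_n$ and $\Phi_n$, let $A$ be the preimage under $\Phi_n$ of the ball of radius $n$. Choose a round ball $K^+$ as in (ii) with $A\subset\inter K^+$, and apply Proposition~\ref{key} to obtain $X$. Let $\chi\co X\to\inter K^+$ be a homeomorphism that is the identity on $X\cap T_0$. Let $K_{n+1}$ be a ball given by the proposition that contains $\chi^{-1}(A)$, and let $\chi'$ be the homeomorphism in (c). Then (i) and (ii) hold. The self-homeomorphism $\psi=\chi\circ(\chi')^{-1}$ of $\inter K^+$ is supported in the open handles $D^2\times\inter D^2\subset h_i$, and $\psi(K_{n+1})=\chi(K_{n+1})$ contains $A$.

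Since $\psi$ need not extend over $\partial K^+$, we lengthen these handles. Outside $K^+$, the surface is a locally finite sequence of isotopies, births and saddles. By general position, the belt circles of the handles $h_i$ can be continued through all of these levels in the complement of $F$. Thus, the handles extend to disjoint, properly embedded copies of $D^2\times\R^2$ in $\R^4-F$. Conjugate $\psi$ on each handle by a radial homeomorphism $\inter D^2\to\R^2$ of the second factor, chosen so that the points of $A$ and $\psi^{-1}(A)$ do not move. Extending by the identity gives a self-homeomorphism $\Psi$ of $\R^4$ fixing $F\cup K_n$, with $A\subset\Psi(K_{n+1})$. Set $\Phi_{n+1}=\Phi_n\circ\Psi$.
\end{proof}

Each step of this proof leaves two choices free. We can preassign the Casson handles to be refined, and we can require $K_{n+1}$ to contain any additional compact subset of $X$. We use both choices in the next section.

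\section{Exotic branched coverings}\label{Branch}

We now apply the construction to the standard plane, starting from a ball that meets it in two knotted disks. We arrange the double branched covers of the resulting curves to be nested inside a fixed exotic $\R^4$. A tilde will denote a double branched cover, or a lift to one.

\subsection{A small exotic $\R^4$}\label{Small}
Let $\Lambda\subset B^4$ be the standard ribbon disk for the $(-3,3,-3)$-pretzel knot, and let $E$ be its exterior. (The two obvious ribbon disks are interchanged by a symmetry.) Bi\v zaca and Gompf \cite{BG} constructed an exotic $\R^4$ as the interior $R$ of $E$ with a Casson handle attached to a 0-framed meridian; see also \cite[Remarks~5.5(d)]{G}. Since a 2-handle in that position gives $B^4$, $R$ embeds in $\R^4$. Let $E_0\subset R$ be $E$ with a boundary collar removed. The h-cobordism that generates $R$ is a product outside $E_0$. We use the resulting theorem in the form given in \cite[Section~3]{group}.

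\begin{thm}\label{DF}
{\rm (DeMichelis--Freedman \cite{DF}; see also \cite{menag}, \cite{BG}.)} Given a homeomorphism $\R^4\to R$, let $R_r$ be the image of the open ball of radius $r$. If $E_0\subset R_r$ and $r<r'$, then no diffeomorphism $R_{r'}\to R_r$ restricts to the identity on $E_0$.
\end{thm}

\begin{cor}\label{nest}
Suppose $E_0\subset V\subset V'\subset R$, where $V$ and $V'$ are open, $V'$ is homeomorphic to $\R^4$, and $V$ has compact closure in $V'$. Then there is a compact subset of $V'$, containing $E_0$, no neighborhood of which embeds in $V$ by a map that is the identity on $E_0$.
\end{cor}

\begin{proof}
Choose a flat topological ball $Z\subset V'$ with $V\subset\inter Z$, and suppose $f$ is such an embedding near $Z$. Then $f(Z)$ is a flat ball in $\inter Z$. By the Annulus Theorem \cite{Q}, some homeomorphism $\R^4\to R$ sends two concentric balls to $f(Z)$ and $Z$. This contradicts Theorem~\ref{DF}.
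\end{proof}

These statements do not depend on orientations. We orient $B^4$ so that $\partial\Lambda$ is the knot $\overline{9_{46}}$, for which $\Lambda$ is a decomposable Lagrangian disk \cite{Ch}. Explicitly, take two split Legendrian unknots whose fronts are the standard two-cusped eyes. Then $\Lambda$ is obtained from their spanning disks by one band, along a Legendrian arc $\gamma$ that runs horizontally out of a cusp of one eye and into a cusp of the other. This band is tangent to $\xi$ at its two ends and makes a left half turn between them.

\begin{lem}\label{start}
Let $K_0$ be the ball pair formed by two parallel copies of $\Lambda$ with opposite orientations.
\begin{itemize}
\item[a)] $K_0$ is diffeomorphic to a model.
\item[b)] $K_0$ embeds in the standard pair $(\R^4,\R^2)$ so that all large round balls are ribbon extensions of it.
\item[c)] The double branched cover of $(\R^4,\R^2)$ has a topological embedding $e_0$ into $R$ that is smooth near $\tilde K_0$, with $E_0\subset e_0(\inter\tilde K_0)$.
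\end{itemize}
\end{lem}

\begin{proof}
(a) View $\Lambda$ as the graph of a Morse function over its immersed ribbon surface in $S^3$, and obtain the parallel copy by translating it in the collar direction. The births of the copy are bounded by slightly smaller concentric eyes. Its band is attached after the first band and runs along the middle of that band, with core $\gamma$ extended to the inner cusps. The four eyes form a standard Legendrian unlink. For any orientations, their positive transverse push-offs therefore bound disjoint standard disks. We can use these as the births, since all systems of disjoint spanning disks for an unlink become isotopic when pushed into $B^4$.

We check that both bands become Legendrian. In a Darboux chart with the core as the oriented $x$-axis, a band is oriented by $\partial_x$ and a normal field $\nu$, and negative tangency means that $\nu$ points along $-\partial_y$. Depending on the orientation of the disk, $\nu$ passes through the directions
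$$-\partial_y,\ \partial_u,\ \partial_y\qquad\text{or}\qquad\partial_y,\ -\partial_u,\ -\partial_y.$$
The tangent to the link is $\nu$ at the initial end and $-\nu$ at the final end. Thus, the transverse push-off tilts $\nu$ toward $\partial_u$ at the initial end and toward $-\partial_u$ at the final end. In both cases this removes the only negative tangency. By (L3), a small Legendrian isotopy moves the second core off the first band, so the two bands can be attached simultaneously. By Lemma~\ref{braid}, $K_0$ is a positive extension of a ball with empty surface, and Proposition~\ref{model} applies.

(b) The two disks cobound $\Lambda\times I$. Joining them by a band across the annulus $\partial\Lambda\times I$ gives a disk that is parallel to the boundary through $\Lambda\times I$. Thus, the standard ball pair is a ribbon extension of $K_0$. Identify its interior with $(\R^4,\R^2)$.

(c) Write $K_0=E\cup(D^2\times\Lambda)$, with surface $\{\pm\frac12\}\times\Lambda$. The double cover of $D^2$ branched at two points is an annulus, so
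$$\tilde K_0=E\cup(S^1\times I\times\Lambda)\cup E',$$
where $E'$ is a second copy of $E$. The band in (b) lifts to a 2-handle $h$, attached with the product framing along $S^1\times\{\frac12\}\times\{p\}$ for some $p\in\partial\Lambda$. The two ribbon disks of the pretzel knot together form an unknotted sphere \cite{S}. Hence, $E'$ embeds in the exterior $S^1\times B^3$ of that sphere, with $S^1\times\Lambda$ sent to the product of $S^1$ with a hemisphere. Replacing $E'$ by $S^1\times B^3$ embeds $\tilde K_0$ in a manifold that is just $E$ with a collar added along $S^1\times\Lambda$. Identify this manifold with $E$. Then $h$ is attached to a 0-framed meridian, and we can assume that $E_0$ lies in the interior of the original copy of $E$. The branched cover of $(\R^4,\R^2)$ now lies in $\inter(E\cup h)$. By Theorem~\ref{FQ}(a), the latter is homeomorphic to $R$ by a map that is the identity on $\inter E$. Removing a thin collar from $K_0$ completes the proof.
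\end{proof}

\subsection{Families of holomorphic planes}\label{Families}
We use two standard counting principles. A compact manifold or pair has only countably many isotopy classes of embeddings in a given manifold or pair. Only countably many diffeomorphism types of manifolds or pairs can agree with a given one outside compact sets.

\begin{proof}[Proof of Theorem~\ref{planes}]
Run the proof of Theorem~\ref{class} with $F=\R^2$, starting from the ball $K_0$ of Lemma~\ref{start}. Along with $K_n$, its model and $\Phi_n$, we carry a topological embedding $e_n$ of the double branched cover of $(\R^4,\R^2)$ into $R$ that is smooth near $\tilde K_n$. Call these data a {\em state}.

To advance a state by one step, choose $K^+$ as before. Each birth and each cabled 1-handle of $T_0$ lifts to a 1-handle, so $\tilde T_0$ is obtained from $\tilde K_n$ by adding a collar and 1-handles. Each $h_i$ lifts to two 2-handles. Apply Theorem~\ref{FQ}(b) with $M$ the image of $e_n$, and assign to $h_i$ a common refinement of the two resulting Casson handles. For the open set $X$ given by Proposition~\ref{key}, we obtain a smooth embedding $\bar e$ of $\tilde X$ into the image of $e_n$, agreeing with $e_n$ near $\tilde K_n$. Choose $K_{n+1}\subset X$. Since $K^+$ is a standard ball pair, part (c) of the proposition gives a homeomorphism of pairs from $(\R^4,\R^2)$ to $X$ that is the identity near $K_{n+1}$. Let $e_{n+1}$ be the composite of its lift with $\bar e$. This agrees with $e_n$ on $\tilde K_n$, and its image lies in that of $e_n$.

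We next give each state two successors. Fix $X$ and $\bar e$ as above. The pair $(\R^4,\R^2)$ can be compressed radially into a bounded subset of itself, and is homeomorphic to $X$, in both cases fixing a neighborhood of $K_n$. Composing gives a topological embedding of pairs $j\co(\R^4,\R^2)\to X$ whose image lies in a compact set $A'\subset X$. For the {\em lower} successor, replace $e_n$ by $\bar e\circ\tilde\jmath$ and then advance by one step. For the {\em upper} successor, advance the original state using $X$ and $\bar e$, choosing $K_{n+1}$ with $A'\subset\inter K_{n+1}$.

Each sequence $s\in\{\text{lower},\text{upper}\}^{\mathbb N}$ now determines a sequence of states. By the proof of Theorem~\ref{class}, the pair $\bigcup K_n$ is diffeomorphic to $(\C^2,P_s)$ for a topologically standard complex curve $P_s$. Its double branched cover is homeomorphic to $\R^4$, and is diffeomorphic to the open set
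$$V_s=\bigcup e_n(\tilde K_n)\subset R,$$
which contains $E_0$. Order the sequences lexicographically. If $s<t$, consider the step at which they first differ. The compact set $\bar e(\tilde A')$ from that step contains $V_s$ and lies in $V_t$. By Corollary~\ref{nest}, no diffeomorphism $V_t\to V_s$ is the identity on $E_0$. By the counting principles, each diffeomorphism type occurs only countably often among the manifolds $V_s$, so each type of end occurs only countably often among the pairs $(\C^2,P_s)$. We can therefore select a continuum of curves with distinct ends, none of which is standard.

Finally, identify $(\C^2,P_s)$ with $\bigcup K_n$, and let $A$ be a compact subset. Choose a disk in $P_s$ containing $A\cap P_s$, and a ball $K_n$ containing both this disk and $A$. This ball pair lies in the standard $(S^4,S^2)$. Remove a point outside $K_n\cup S^2$, and identify what remains with $\inter K_{n+1}$ rel $K_n$. The image of $S^2$ is an unknotted sphere that agrees with $P_s$ in $K_n$. Thus, $P_s$ is generated by unknots.
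\end{proof}

\subsection{Knotted surfaces}\label{Surfaces}
To alter other surfaces, we take end sums with the planes $P_s$, as in \cite[Section~4.3]{G}. The uncountable families obtained there require the branched cover to embed in a definite manifold. We avoid this hypothesis by discarding everything except a collar of the end and passing to its universal cover. The last step of the argument follows \cite[Lemma~7.3]{MinGen}.

\begin{proof}[Proof of Theorem~\ref{compact}]
Let $J$ be the given component of $\partial F$, and let $Y$ be the component of $\partial W$ containing it. Let $F_s=\inter F\natural P_s\subset\inter W$ be the end sum along a ray approaching $J$. This is topologically isotopic to $\inter F$, since $P_s$ is topologically standard. It suffices to show that each diffeomorphism type of pair occurs for only countably many sequences $s$.

Suppose not. Since $\inter F$ has finitely many ends, uncountably many of the pairs are related by diffeomorphisms preserving the end at $J$. Discard the other ends of the surface. The corresponding pairs
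$$Z_s=(Y\times\R,J\times\R)\natural(\R^4,P_s),$$
summed at $+\infty$, are then diffeomorphic outside compact sets. By the counting principles, there are $s<t$ and a diffeomorphism $Z_t\to Z_s$ that is the identity on $K_0$.

Regard $Y$ as an orbifold with singular locus $J$ of order 2. A bad 2-suborbifold would be a sphere meeting $J$ once, so there is none. By the Orbifold Theorem \cite[Corollary~1.3]{BLP}, the orbifold is finitely covered by a closed manifold. Let $\hat Y$ be its universal cover. By geometrization, each prime summand of a closed, orientable 3-manifold is covered by $S^3$, $\R^3$ or $S^2\times\R$, so every compact submanifold of $\hat Y$ embeds in $S^3$.

The universal orbifold cover $\hat Z_s$ of $Z_s$ is an end sum of $\hat Y\times\R$ with copies of $V_s$. Our diffeomorphism lifts, and restricts to an embedding of $V_t$ in $\hat Z_s$ that sends $E_0$ by the identity into one copy of $V_s$. Any compact subset of $\hat Z_s$ lies in a finite boundary sum of compact pieces of the summands. Each piece embeds in $\R^4$, because $V_s\subset R\subset\R^4$. Hence, the boundary sum embeds in the distinguished copy of $V_s$, fixing $E_0$. Thus, every compact submanifold of $V_t$ containing $E_0$ embeds in $V_s$ rel $E_0$, contradicting Corollary~\ref{nest}.
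\end{proof}

\subsection{Genus at infinity}\label{Genus}
Adding the point at infinity turns a plane in $\R^4$ into a sphere in $S^4$ that is smooth except at one point. Its {\em genus at infinity} $g^\infty$ is the least genus needed to replace a disk around that point by a smooth surface, within arbitrarily small neighborhoods. The {\em kinkiness at infinity} $\kappa^\infty=(\kappa^\infty_+,\kappa^\infty_-)$ similarly records the least number of double points of each sign needed in an immersed disk \cite[Definition~1.2]{G}. Both depend only on the singularity.

\begin{proof}[Proof of Theorem~\ref{kink}]
The case $m=n=0$ is \cite[Theorem~1.5(a)]{G}. Otherwise, we may assume $m>0$ after reversing orientation. By \cite[Theorem~3.2 and Remark~3.5]{G}, there are uncountably many topological spheres $S_t\subset\C P^2$ whose complements are pairwise nondiffeomorphic. Each is the union of a smooth disk with a core of a Casson handle, and is smooth except at one point, where the singularity has kinkiness $(m,n)$ and genus $\max\{m,n\}$. As in the proof of \cite[Theorem~1.3]{G}, embed that Casson handle in the 2-handle of a tubular neighborhood of the standard $S^2\subset S^4$, and delete the singular point. This gives an exotic plane $P'_t$ with the same singularity at infinity, and hence with the required invariants.

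A neighborhood of $S_t$ is obtained from a neighborhood of a small disk around the singular point by attaching a 2-handle along the boundary of that disk. Thus, the end of $\C P^2-S_t$ is determined by the end of $(\R^4,P'_t)$ together with an integer framing. Only countably many of the complements can have a given end, so only countably many of the planes $P'_t$ lie in any isotopy class.
\end{proof}

\section{Open questions}\label{Questions}

Our construction controls the smooth type of a complex curve, but not its conformal type. Each plane of Theorem~\ref{planes} is biholomorphic to the disk or to $\C$. The necks produced by Mergelyan's Theorem are thin, and we have not been able to arrange the second alternative.

\begin{ques}
Is some exotic plane the image of a proper holomorphic embedding of $\C$ into $\C^2$?
\end{ques}

Theorem~\ref{class} provides one complex curve in each possible topological class, and Theorem~\ref{planes} provides a continuum in the class of the line. The argument for Theorem~\ref{compact} needs a smooth collar at infinity, so it does not apply to the general curves of Theorem~\ref{class}.

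\begin{quess}
Is every complex curve in $\C^2$ topologically isotopic to uncountably many smoothly distinct complex curves? Can the hypothesis on spheres be removed from Theorem~\ref{compact}? Does Theorem~\ref{kink} hold when $m$ or $n$ is infinite?
\end{quess}

\end{document}
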